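\documentclass[12pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb,cite}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defin}[prop]{Definition}

\newenvironment{proofOF}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

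\title{Large time asymptotics of isolated spin chains:\\ KPZ exponents without noise or integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \sloppy

\begin{abstract}
We study translation invariant quantum spin chains of any spin and any finite range which conserve one component of the magnetization and have a tilted ferromagnetic state as an eigenstate. The evolution is unitary and no integrability is assumed.

We prove that almost every such chain has the KPZ exponents in this state: up to logarithmic factors, correlations spread over a distance $t^{2/3}$ and the height function fluctuates on the scale $t^{1/3}$. More precisely, for almost every value of the Heisenberg coupling this happens if and only if the current has non-zero second derivative as a function of the density. The proof compares the Hamiltonian with the blocking and pushing moves of PushASEP.
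\end{abstract}

\section{Introduction}\label{sectIntro}
This paper is about the Kardar-Parisi-Zhang (KPZ) hypothesis for systems that are neither stochastic nor exactly solvable. The hypothesis concerns a one-dimensional system with a conserved density $\rho$ and mean current $j(\rho)$. It predicts that if $j''(\rho)\neq0$, then correlations spread as $t^{2/3}$ and the associated height function has fluctuations of order $t^{1/3}$. Borodin and Ferrari~\cite{BF08} found these exponents for PushASEP, a solvable exclusion process with blocking and pushing, and pointed out that they agree with this criterion even when the drift vanishes. The criterion does not refer to solvability or to an external noise, and it is expected to apply to Hamiltonian dynamics too~\cite{vB12,Sp14}. We prove it for a large class of Hamiltonians.

Take a chain of quantum spins of length $s$, with a translation invariant Hamiltonian $H$ of finite range that conserves the total $S^3$. We regard $S^3_x+s$ as the number of particles at $x$. Our only further assumption is that the state in which all spins point in the same tilted direction is an eigenstate of $H$. The tilt determines the density $\rho$. The particle numbers at different sites are then independent, as in the stationary PushASEP, and the state carries a current $j(\rho)$.

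The class contains every rotation invariant interaction, to which one may add a Dzyaloshinskii-Moriya term. After a change of frame it contains the XXZ chain of any spin in its spin helix state, which for $s=1/2$ has been prepared with cold atoms~\cite{Jep22}. In the physics literature such eigenstates are called ferromagnetic many-body scars~\cite{MM22,RWF24,Om26}.

Our main result, Theorem~\ref{ThmMain}, reads as follows. Add to $H$ a nearest neighbor Heisenberg interaction of strength $\kappa$; this changes neither the eigenstate nor $j$. Then for almost every $\kappa$ the chain has the exponents $2/3$ and $1/3$ if $j''(\rho)\neq0$, and it is at most diffusive if $j''(\rho)=0$. Both statements hold at all large times, up to powers of $\ln t$. In particular, almost every Hamiltonian of the class has the KPZ exponents.

The proof has an analytic part and a probabilistic part.

The analytic part is spectral averaging. The Heisenberg interaction is a positive operator, and an imaginary value of $\kappa$ turns it into a dissipation. The resolvent of the isolated chain is therefore a boundary value of the resolvent of a dissipative system, and estimates for the latter pass to almost every real $\kappa$.

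The dissipative system is in general not a Markov process. It has no couplings, no monotonicity and no exact formulas. Here PushASEP enters. We show that, up to an error of logarithmic size, $\I H$ is a linear combination of three Markov generators: the blocking move of PushASEP, its pushing move, and the mirror image of the pushing move. The coefficients can have any signs, so the combination is still not Markovian. However, we construct an explicit modification of the particle density, from the maximum of a two-sided random walk, which each of the three generators transports almost rigidly. By linearity the same is true for $\I H$, and this gives the resolvent estimates.

Let us state the limits of the result. It concerns the product eigenstates, not thermal states. Exceptional values of $\kappa$ do exist. For a general chain we obtain the exponents but no limit law. We identify a limit only for the nearest neighbor chain of spin $1/2$, where the time-ordered correlations, averaged over $\kappa$, converge to those of the stationary KPZ fixed point (Theorem~\ref{ThmLimit}).

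\vspace{0.5em}
\emph{Previous results.} For solvable stochastic models the space-like results of~\cite{BF08} have been completed by the KPZ fixed point~\cite{MQR21}, the directed landscape~\cite{DOV22} and multi-time formulas~\cite{JR21,Liu22}. For ASEP the exponents were obtained in~\cite{BS10}, and convergence to the KPZ fixed point is proved in~\cite{ACH24}. Quastel and Valk\'o~\cite{QV07} obtained the $t^{1/3}$ law for the diffusivity of finite range exclusion processes by comparing resolvents with TASEP. For lattice gases with a general current and $j''\neq0$ they placed the diffusivity between $t^{1/4}$ and $t^{1/2}$, in the sense of Laplace transforms~\cite{QV13}. Universality for last passage percolation is the subject of the recent preprint~\cite{BYZ26}.

For isolated quantum systems, KPZ scaling was observed numerically in the integrable Heisenberg chain at infinite temperature~\cite{LZP19}; see the review~\cite{BGI21}, and the preprint~\cite{XXZ26} on the exponents of that chain. It has been reported for chaotic quantum circuits in~\cite{SDKH26}. Closest to our setting are the simulations of~\cite{MCFM25}, for a tower of scars outside our class, which are compatible with the dynamical exponent $3/2$. We know of no earlier proof of the KPZ exponents for a class of Hamiltonians that does not rely on integrability.

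Several of our tools are borrowed. Spectral averaging comes from the theory of random operators~\cite{Ll69,SW86}. The relation between ASEP and the XXZ chain is classical~\cite{GS92}. The resolvent method goes back to~\cite{LQSY04}, the divergence condition is that of~\cite{QV13}, and the dyadic replacement scheme is modeled on~\cite{GJ14}. Walks with two nearby densities are a standard device of the coupling approach to the KPZ exponents~\cite{BCS06,EJS23}.

\vspace{0.5em}
\emph{Outline.} Section~\ref{sectModel} contains the definitions and the results. In Section~\ref{sectGen} we write the Hamiltonian in terms of particles and compare it with the PushASEP moves. The modified density is constructed in Section~\ref{sectDressed}. In Section~\ref{sectAsympt} we estimate the resolvent and prove the two theorems.

\section{The spin chains and limit results}\label{sectModel}
\subsection{The spin chains}
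Fix $s\in\{\frac12,1,\frac32,\ldots\}$ and set $m=2s$. At each $x\in\Z$ there is a copy of $\mathbb{C}^{m+1}$ with spin operators $\mathbf S_x=(S^1_x,S^2_x,S^3_x)$ and $S_x^\pm=S^1_x\pm\I S^2_x$. The particle number $n_x=S^3_x+s$ has the standard eigenbasis $|0\ra,\ldots,|m\ra$. For $\rho\in(0,1)$ let
\begin{equation}
\Phi_\rho=\bigotimes_x\ \sum_{n=0}^m\binom mn^{1/2}\rho^{n/2}(1-\rho)^{(m-n)/2}|n\ra .
\end{equation}
In this state all spins point in the same direction, at the angle $\arccos(2\rho-1)$ from the third axis. We write $\la\cdot\ra_\rho$ for the expectation in $\Phi_\rho$. The $n_x$ are independent binomial variables, with variance $\chi=m\rho(1-\rho)$.

\begin{defin}\label{DefAdm}
An \emph{admissible interaction} of range $r_0$ is a self-adjoint operator $h$ on the spins $0,\ldots,r_0-1$ such that
\begin{itemize}
\item[(i)] $h$ commutes with $n_0+\cdots+n_{r_0-1}$;
\item[(ii)] on every large ring $\Z/N\Z$, the state $\Phi_\rho$ is an eigenvector of the sum $H$ of all translates of $h$.
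\end{itemize}
\end{defin}
After subtracting a constant from $h$ we have $H\Phi_\rho=0$. Since $\Phi_{\rho'}$ is proportional to $\exp(c\sum_x n_x)\Phi_\rho$ for some $c$, condition (ii) does not depend on $\rho$.

The current across the bond $(x,x+1)$ is the local operator $J_x=\I[H,\sum_{y>x}n_y]$. It satisfies $\I[H,n_x]=J_{x-1}-J_x$. The mean current and the characteristic speed are
\begin{equation}\label{eqj}
j(\rho)=\la J_0\ra_\rho=\Big\la\I\Big[h,\sum_{x=0}^{r_0-1}x\,n_x\Big]\Big\ra_\rho,\qquad v=j'(\rho)/m .
\end{equation}

Here are the two basic examples.\\[0.5em]
(a) \emph{Rotation invariant interactions.} Such an $h$ acts as a scalar on the multiplet of maximal total spin. Hence it is admissible and $j=0$.\\[0.5em]
(b) \emph{The Dzyaloshinskii-Moriya interaction} $h^{\rm DM}=S^2_0S^1_1-S^1_0S^2_1$. We have $\I h^{\rm DM}=\frac12(S_0^+S_1^--S_0^-S_1^+)$ and $S_0^+S_1^-\Phi_\rho=n_0(m-n_1)\Phi_\rho$. Thus $\I h^{\rm DM}\Phi_\rho=s(n_0-n_1)\Phi_\rho$, which telescopes. So $h^{\rm DM}$ is admissible, and $j(\rho)=m^2\rho(1-\rho)$.\\[0.5em]
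For a general admissible $h$ the function $j$ is a polynomial, which need not be quadratic. Given $h$, we study the family of Hamiltonians
\begin{equation}
H_\kappa=H+\kappa D,\qquad D=\sum_x\big(s^2-\mathbf S_x\cdot\mathbf S_{x+1}\big),\qquad\kappa\in\R .
\end{equation}
They are all admissible and have the same mean current.

\subsection{Two-point function and height function}
On the infinite chain the evolution $O(t)=e^{\I tH_\kappa}Oe^{-\I tH_\kappa}$ of a local operator is defined as a limit of finite chains, by the Lieb-Robinson bound~\cite{LR72,NOS06}. The state $\la\cdot\ra_\rho$ is stationary. The two-point function and its squared width are
\begin{equation}
S(x,t)=\la n_x(t)n_0\ra_\rho-(m\rho)^2,\qquad\sigma^2(t)=\sum_{x\in\Z}(x-vt)^2\Re S(x,t).
\end{equation}
The height function is the self-adjoint operator
\begin{equation}
Q(x,t)=\int_0^tJ_0(u)\,\dx u-\sum_{y=1}^xn_y(t),
\end{equation}
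where $J_0$ is the current of $H_\kappa$, and $\sum_{y=1}^x$ means $-\sum_{y=x+1}^0$ if $x<0$. As for exclusion processes, it counts the particles that cross the segment from $(0,0)$ to $(x,t)$. We write $\Var Q=\la Q^2\ra_\rho-\la Q\ra_\rho^2$.

\subsection{Scaling exponents}
\begin{thm}[KPZ hypothesis]\label{ThmMain}
Let $h$ be an admissible interaction, for any spin and of any range, and let $\rho\in(0,1)$. There is a constant $C$ such that, for Lebesgue almost every $\kappa\in\R$ and all $t\geq t_0(\kappa)$, the chain $H_\kappa$ satisfies the following.
\begin{itemize}
\item[(a)] If $j''(\rho)\neq0$, then
\begin{align}
t^{4/3}(\ln t)^{-C}&\leq\sigma^2(t)\leq t^{4/3}(\ln t)^{C},\label{eqMain1}\\
t^{2/3}(\ln t)^{-C}&\leq\Var Q(\lfloor vt\rfloor,t)\leq t^{2/3}(\ln t)^{C}.\label{eqMain2}
\end{align}
\item[(b)] If $j''(\rho)=0$, then $\sigma^2(t)\leq t(\ln t)^C$ and $\Var Q(\lfloor vt\rfloor,t)\leq t^{1/2}(\ln t)^C$.
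\end{itemize}
\end{thm}
This is proved in Section~\ref{sectAsympt}. The admissible interactions of a given range $r_0\geq2$ form a finite dimensional real vector space. It contains the Heisenberg interaction, and $j''(\rho)$ is a linear functional on it, non-zero by example (b). Fubini's theorem thus gives the following.

\begin{cor}[Generic chains]
Fix $s$, $r_0\geq2$ and $\rho\in(0,1)$. For Lebesgue almost every admissible interaction of range $r_0$, the bounds (\ref{eqMain1}) and (\ref{eqMain2}) hold for some $C$ and all large $t$.
\end{cor}

Another special case is the XXZ chain
\begin{equation}\label{eqXXZ}
\sum_x\big(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\cos\gamma\,S^3_xS^3_{x+1}\big),\qquad\gamma\in(0,\pi).
\end{equation}
Its helix state is obtained from $\Phi_\rho$ by rotating the spin at $x$ through the angle $\gamma x$ about the third axis. Undoing the rotations leaves the $n_x$ unchanged and turns the interaction into $\cos\gamma\,\mathbf S_0\cdot\mathbf S_1\pm\sin\gamma\,h^{\rm DM}$.

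\begin{cor}[Helix states]
Fix any spin $s$ and any $\rho\in(0,1)$. For almost every $\gamma$, the chain (\ref{eqXXZ}) in its helix state satisfies (\ref{eqMain1}) and (\ref{eqMain2}) for all large $t$.
\end{cor}

\textbf{Remark:} ``almost every'' cannot be replaced by ``every''. For $s=1/2$, $h=h^{\rm DM}$ and $\kappa=0$ the chain is a system of free fermions. The total current is then conserved and $\sigma^2(t)=\chi^2t^2$.

\subsection{Limit process}
In this subsection $s=1/2$ and $h=h^{\rm DM}$, so that $j(\rho)=\rho(1-\rho)$. Define the rescaled increments of the height function by
\begin{equation}\label{eqXT}
X_T(u,\tau)=T^{-1/3}\sum_{y=\lfloor v\tau T\rfloor+1}^{\lfloor v\tau T+uT^{2/3}\rfloor}\big(n_y(\tau T)-\rho\big).
\end{equation}
For fixed $\tau$ these operators commute. Let $\mathfrak h(\tau,u)$ be the KPZ fixed point~\cite{MQR21} started from a two-sided Brownian motion with $\E\,\mathfrak h(0,u)^2=2|u|$, and set
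\begin{equation}
\mathcal X(u,\tau)=\chi^{2/3}\big[\mathfrak h\big(\tau,u/(2\chi^{1/3})\big)-\mathfrak h(\tau,0)\big].
\end{equation}
We will use the following result of~\cite{ACH24}. Consider ASEP on $\Z$ with right jump rate $p\geq1$ and left jump rate $p-1$, started from the Bernoulli measure of density $\rho$. Then the process (\ref{eqXT}) built from its occupation variables converges to $\mathcal X$ in the sense of finite dimensional distributions.

\begin{thm}[Convergence of averaged correlations]\label{ThmLimit}
Let $0\leq\tau_1\leq\cdots\leq\tau_l$. Let $G_1,\ldots,G_l$ be bounded continuous functionals, each depending on the values of a function at finitely many points. Then, for every probability density $w$ on $\R$,
\begin{equation}\label{eqLimit}
\lim_{T\to\infty}\int_\R\big\la G_1(X_T(\cdot,\tau_1))\cdots G_l(X_T(\cdot,\tau_l))\big\ra_\rho\,w(\kappa)\,\dx\kappa
=\E\prod_{i=1}^lG_i(\mathcal X(\cdot,\tau_i)).
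\end{equation}
\end{thm}
The density $w$ may be supported in an arbitrarily short interval. The result of~\cite{ACH24} is not used for Theorem~\ref{ThmMain}.

\section{Finite volume generators}\label{sectGen}
From now on $h$ and $\rho$ are fixed, and we work on a ring of $N$ spins with $N$ large. The letters $c,C$ denote positive constants depending only on $h$ and $\rho$. We write $a\lesssim b$ if $a\leq(\ln N)^Cb$ for all large $N$. A quantity is \emph{negligible} if it decays faster than any power of $N$.

\subsection{Particle representation}
We realize the spin at $x$ as the symmetric subspace of $m$ spins $1/2$, placed at the \emph{sites} $mx,\ldots,mx+m-1$, which form the \emph{cell} $x$. We extend $h$ by zero to the orthogonal complement of the product of the symmetric subspaces of its $r_0$ cells. The original Hilbert space is invariant under the extended $H$, and on it nothing changes.

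Let $\nu$ be the Bernoulli measure of density $\rho$ on configurations $\eta\in\{0,1\}^{\Z/mN\Z}$. We identify $F\in L^2(\nu)$ with the vector $\sum_\eta F(\eta)\sqrt{\nu(\eta)}|\eta\ra$. The scalar product $\la\cdot,\cdot\ra$ is antilinear in its first argument. Then $\Phi_\rho$ is the constant function $1$, and $n_x$ is multiplication by the number of particles in the cell $x$. An operator that conserves the number of particles has the same matrix in both pictures, whatever $\rho$ is. We write $\bar\eta_y=\eta_y-\rho$, and $\E_{\rho'}$ for the Bernoulli expectation at density $\rho'$. A subscript $y$ on a function or an operator denotes translation by $y$ sites; the only exceptions are $n_x$ and $J_x$, which keep their meaning.

Let $P_{y,z}$ exchange the sites $y$ and $z$, and set
\begin{equation}
\cE(F)=\sum_y\|P_{y,y+1}F-F\|^2 .
\end{equation}
The Heisenberg interaction is $D=\frac12\sum(1-P_{y,z})$, where the sum is over unordered pairs of sites in neighboring cells. Each of these exchanges is a product of boundedly many nearest neighbor exchanges, and conversely. Hence
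\begin{equation}\label{eqDE}
c\,\cE(F)\leq\la F,DF\ra\leq C\,\cE(F).
\end{equation}

\begin{defin}
An operator $B$ is \emph{divergence free of range $r$} if $B=\sum_{y\in m\Z}b_y$, where $b$ acts on the sites $[0,r)$, conserves the number of particles, and satisfies
\begin{equation}
b1=0,\qquad b^*1=g-g_m
\end{equation}
for a real function $g$ of the sites $[0,r-m)$. We call $\Lambda(\rho')=\E_{\rho'}g$ the \emph{potential} of $B$.
\end{defin}
Here and below, $y\in m\Z$ runs once around the ring. Real linear combinations of divergence free operators are divergence free.

\begin{lem}\label{LemDivFree}
The operator $\I H$ is divergence free of range $mr_0$, and its potential satisfies $j(\rho')=-\rho'(1-\rho')\Lambda'(\rho')$ for all $\rho'$.
\end{lem}
\begin{proofOF}{Lemma~\ref{LemDivFree}}
Expand the function $h1$ in the monomials $\prod_{y\in A}\bar\eta_y$. Since $H1=0$ on all large rings, the constant term vanishes, and the coefficients add up to zero over each class of sets $A$ that are translates of each other by multiples of $m$. Therefore $h1=u-u_m$ for a function $u$ of the sites $[0,mr_0-m)$.

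Set $b=\I(h-h1)$, where $h1$ acts by multiplication. Then $\sum_{y\in m\Z}b_y=\I H$, $b1=0$ and $b^*1=2\Im(h1)$. So we can take $g=2\Im u$. With $X=\sum_{x=0}^{r_0-1}xn_x$ we have $\I[h,X]1=bX$. By (\ref{eqj}),
\[
j(\rho')=\E_{\rho'}[(g-g_m)X]=-\sum_x\Cov_{\rho'}(g,n_x)=-\rho'(1-\rho')\Lambda'(\rho').\qedhere
\]
\end{proofOF}

\subsection{The PushASEP moves}
Let $l_0=\lceil\ln^2N\rceil$. Let $L_1,L_2,L_3$ be the Markov generators that perform the following moves at rate one, at every position on the ring:
\begin{equation}\label{eqMoves}
L_1:\ 10\to01,\qquad L_2:\ 01^l\to1^l0,\qquad L_3:\ 0^l1\to10^l,\qquad1\leq l\leq l_0 .
\end{equation}
Apart from the cutoff $l_0$, the operators $L_1$ and $L_2$ generate the right and the left jumps of PushASEP~\cite{BF08}. The operator $L_3$ is obtained from $L_2$ by reflecting space and exchanging particles with holes.

For a single move on the sites $0,\ldots,l$, the function $b^*1$ is the indicator of the final pattern minus the indicator of the initial one. In the three cases it equals $g-g_1$, with
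\[
g=-\eta_0,\qquad g=\eta_0\cdots\eta_{l-1},\qquad g=-(1-\eta_0)\cdots(1-\eta_{l-1}).
\]
Grouping $m$ consecutive positions, we see that the $L_i$ are divergence free of range $l_0+m$. Up to negligible errors in their first three derivatives at $\rho$, their potentials $\Lambda_i$ and currents $j_i=-\rho(1-\rho)\Lambda_i'$ are
\begin{equation}\label{eqji}
\begin{aligned}
\Lambda_1&=-\rho,&\Lambda_2&=\frac{\rho}{1-\rho},&\Lambda_3&=-\frac{1-\rho}{\rho},\\
j_1&=\rho(1-\rho),\qquad&j_2&=-\frac{\rho}{1-\rho},\qquad&j_3&=-\frac{1-\rho}{\rho}.
\end{aligned}
\end{equation}
Below, $j_i$ always denotes the function in (\ref{eqji}). The three vectors $(\Lambda_i',\Lambda_i'',\Lambda_i''')$ have the sign patterns $(-,0,0)$, $(+,+,+)$ and $(+,-,+)$, so they are linearly independent. Hence there are real numbers $\alpha_1,\alpha_2,\alpha_3$, bounded in $N$, such that the potential of
\begin{equation}\label{eqB}
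B=\I H-\alpha_1L_1-\alpha_2L_2-\alpha_3L_3
\end{equation}
has vanishing first three derivatives at $\rho$. By Lemma~\ref{LemDivFree},
\begin{equation}\label{eqSpeeds}
j'(\rho)-\sum_i\alpha_ij_i'(\rho)\quad\text{is negligible.}
\end{equation}

\subsection{Comparison}
The next result says that the remainder $B$ is, up to logarithms, no larger than a symmetric exclusion generator.

\begin{prop}\label{PropComparison}
Let $B$ be divergence free with $r,\|b\|,\|g\|_\infty\lesssim1$ and $\Lambda'(\rho)=\Lambda''(\rho)=\Lambda'''(\rho)=0$. Then, for all $G$ and all $F$ with $\|F\|_\infty\leq N^3$,
\begin{equation}\label{eqComparison}
|\la G,BF\ra|\lesssim\cE(G)^{1/2}\big(1+\cE(F)\big)^{1/2}.
\end{equation}
\end{prop}
The proof uses two lemmas collected in Section~\ref{sectLemmas}. For an interval $I$, let $\Pi_I$ be the average over all permutations of the sites in $I$. Let $\Pi$ be the average over all permutations of the ring. For a function $g$ of the sites $[0,r)$ and $\ell\geq r$ we write $g^\ell=\Pi_{[0,\ell)}g$. The scale $\ell$ will run over $r,2r,4r,\ldots,\ell_*$, where $\ell_*$ is the last of these numbers not exceeding $N/10$.

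\begin{proofOF}{Proposition~\ref{PropComparison}}
Subtracting a constant from $g$, we may assume that $\Lambda(\rho)=0$. Then Lemma~\ref{LemSym} applies to $g$ with $d=4$. Define
\[
G^{\ell,y}=\frac1\ell\sum_{i=1}^\ell\Pi_{[y-i,\,y-i+5\ell)}G .
\]
This function is invariant under permutations of $[y,y+4\ell)$. Moreover, $G^{\ell,y}-G^{\ell,y-1}$ is $1/\ell$ times the difference of two of the averages $\Pi_IG$. By (\ref{eqPoincare}),
\begin{equation}\label{eqGl}
\sum_y\|G-G^{\ell,y}\|^2\leq C\ell^3\cE(G),\qquad\sum_y\|G^{\ell,y}-G^{\ell,y-m}\|^2\leq C\ell\,\cE(G).
\end{equation}
For a real function $\gamma$ set
\[
\cB_\ell(\gamma)=\sum_{y\in m\Z}\la G^{\ell,y},(\gamma_y-\gamma_{y+m})F\ra .
\]
We have the telescoping identity
\begin{multline*}
\la G,BF\ra=\big[\la G,BF\ra-\cB_r(g)\big]+\cB_r(g-g^r)+\sum_{\ell<\ell_*}\cB_{2\ell}(g^\ell-g^{2\ell})\\
+\sum_{\ell<\ell_*}\big[\cB_\ell(g^\ell)-\cB_{2\ell}(g^\ell)\big]+\cB_{\ell_*}(g^{\ell_*}).
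\end{multline*}
There are $\Or(\ln N)$ terms, so it suffices to bound each of them by the right side of (\ref{eqComparison}).

\emph{The first term.} Multiplication by $G^{r,y}$ commutes with $b_y^*$, because $b_y$ conserves the number of particles in $[y,y+r)$. Thus $\cB_r(g)=\sum_{y\in m\Z}\la G^{r,y},b_yF\ra$. For the same reason, and since $b1=0$, we have $b_y\Pi_{[y,y+r)}F=0$. The first term therefore equals
\[
\sum_{y\in m\Z}\big\la G-G^{r,y},\,b_y(F-\Pi_{[y,y+r)}F)\big\ra ,
\]
and its modulus is at most $Cr^3\|b\|\,\cE(G)^{1/2}\cE(F)^{1/2}$.

\emph{Changing the scale of $g$.} These terms have the form $\cB_\ell(\gamma)$, with $\gamma=g-g^r$ for $\ell=r$ and $\gamma=g^{\ell/2}-g^\ell$ for $\ell>r$. In both cases $\Pi_{[0,\ell)}\gamma=0$. Summation by parts gives
\[
\cB_\ell(\gamma)=\sum_{y\in m\Z}\big\la G^{\ell,y}-G^{\ell,y-m},\,\gamma_y\,(F-\Pi_{[y,y+\ell)}F)\big\ra .
\]
We could subtract $\Pi_{[y,y+\ell)}F$ because both this function and $G^{\ell,y}-G^{\ell,y-m}$ are invariant under permutations of $[y,y+\ell)$. Apply the Cauchy-Schwarz inequality. The factor with $G$ contributes $\ell^{1/2}$ by (\ref{eqGl}). The function $\gamma$ contributes $\ell^{-2}$ by Lemma~\ref{LemSym}, or trivially if $\ell=r\lesssim1$. The factor with $F$ contributes $\ell^{3/2}$ by (\ref{eqPoincare}). The powers of $\ell$ cancel.

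\emph{Changing the scale of $G$.} The function $g^\ell_z-g^\ell_{z+1}$ is odd under $P_{z,z+\ell}$. For $y\leq z<y+m$ the function $G^{\ell,y}-G^{2\ell,y}$ is even under this exchange. Hence
\[
\cB_\ell(g^\ell)-\cB_{2\ell}(g^\ell)=\frac12\sum_{y\in m\Z}\sum_{z=y}^{y+m-1}\big\la G^{\ell,y}-G^{2\ell,y},\,(g^\ell_z-g^\ell_{z+1})(F-P_{z,z+\ell}F)\big\ra .
\]
The three factors now contribute $\ell^{3/2}$ by (\ref{eqGl}), $\ell^{-5/2}$ by Lemma~\ref{LemSym}, and $\ell$ by (\ref{eqMoving}). Again the powers cancel.

\emph{The last term.} Since $\sum_{y\in m\Z}(g^{\ell_*}_y-g^{\ell_*}_{y+m})=0$, we may replace $G^{\ell_*,y}$ by $G^{\ell_*,y}-\Pi G$ in $\cB_{\ell_*}(g^{\ell_*})$. By (\ref{eqPoincare}) for the whole ring, $\sum_y\|G-\Pi G\|^2\leq C\ell_*^3\cE(G)$. So the preceding argument applies with $\Pi G$ in place of $G^{2\ell,y}$.
\end{proofOF}

We also need a simpler estimate of the same kind for sums of local functions.

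\begin{prop}\label{PropCubic}
Let $w$ be a fixed local function with $\E_{\rho'}w=\Or(|\rho'-\rho|^3)$. Let $k\in\frac{2\pi}N\Z$ with $0<|k|\leq\pi$. Then, for all $G$,
\begin{equation}
\Big|\Big\la G,\sum_{x\in\Z/N\Z}e^{\I kx}w_{mx}\Big\ra\Big|\lesssim N^{1/2}\cE(G)^{1/2}.
\end{equation}
\end{prop}
\begin{proofOF}{Proposition~\ref{PropCubic}}
We may assume that $w$ depends on the sites $[0,r)$. Write
\[
w=(w-w^r)+\sum_{\ell>r}(w^{\ell/2}-w^\ell)+(w^{\ell_*}-\Pi w)+\Pi w .
\]
The last term is translation invariant and does not contribute, since $\sum_xe^{\I kx}=0$. Each other term $\gamma$ satisfies $\Pi_{[0,\ell)}\gamma=0$ and $\|\gamma\|\lesssim\ell^{-3/2}$ for the corresponding $\ell$, by Lemma~\ref{LemSym} with $d=3$. (For $w^{\ell_*}-\Pi w$ take $\ell=mN$.) By (\ref{eqPoincare}) its contribution is at most
\[
\sum_x\|G-\Pi_{[mx,mx+\ell)}G\|\,\|\gamma\|\lesssim N^{1/2}\ell^{3/2}\cE(G)^{1/2}\ell^{-3/2}.\qedhere
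\]
\end{proofOF}

\subsection{Some lemmas}\label{sectLemmas}
Let $\cE_I$ be the part of $\cE$ that comes from the bonds inside the interval $I$.

\begin{lem}\label{LemStandard}
For all $F$, all intervals $I$, and all $z$ and $\ell$,
\begin{align}
\|F-\Pi_IF\|^2&\leq C|I|^2\cE_I(F),\label{eqPoincare}\\
\|F-P_{z,z+\ell}F\|^2&\leq C\ell\,\cE_{[z,z+\ell]}(F).\label{eqMoving}
\end{align}
\end{lem}
\begin{proofOF}{Lemma~\ref{LemStandard}}
The first inequality is the spectral gap bound for symmetric simple exclusion on an interval, which is uniform in the number of particles~\cite{Qu92}. For the second, write $P_{z,z+\ell}$ as a product of $2\ell-1$ nearest neighbor exchanges, using each bond at most twice, and apply the triangle and Cauchy-Schwarz inequalities.
\end{proofOF}

\begin{lem}\label{LemSym}
Let $g$ be a function of the sites $[0,r)$ with $r,\|g\|_\infty\lesssim1$. Assume that the polynomial $\rho'\mapsto\E_{\rho'}g$ has a zero of order at least $d$ at $\rho$, where $d$ is $3$ or $4$. Then, for $r\leq\ell\leq N/10$ and every function $u$ with $\|u\|_\infty\leq2N^3$,
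\begin{equation}
\|g^\ell u\|\lesssim\ell^{-d/2}\big(\|u\|+N^{-1}\big),\qquad\|(g^\ell-g^\ell_1)u\|\lesssim\ell^{-(d+1)/2}\big(\|u\|+N^{-1}\big).
\end{equation}
\end{lem}
\begin{proofOF}{Lemma~\ref{LemSym}}
Let $p=\ln N$. By H\"older's inequality,
\[
\|\gamma u\|\leq\|\gamma\|_p\|u\|^{1-2/p}\|u\|_\infty^{2/p}\leq C\|\gamma\|_p\big(\|u\|+N^{-1}\big).
\]
So it suffices to bound $g^\ell$ and $g^\ell-g^\ell_1$ in $L^p$.

Write $g=\sum_Ac_Ae_A$ in the orthonormal basis $e_A=\prod_{y\in A}\big(\bar\eta_y/\sqrt{\rho(1-\rho)}\big)$, and let $c_a=\sum_{|A|=a}c_A$. The number $c_a$ is proportional to the $a$th derivative of $\E_{\rho'}g$ at $\rho$, so it vanishes for $a<d$. The part of $g^\ell$ of degree $a$ is $c_a\binom\ell a^{-1}\sum e_A$, the sum being over the subsets of $[0,\ell)$ of size $a$. Its squared norm is
\[
|c_a|^2\binom\ell a^{-1}\leq\|g\|^2\binom ra\binom\ell a^{-1}\leq\|g\|^2(r/\ell)^a .
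\]
For $g^\ell-g^\ell_1$ this squared norm is multiplied by $2a/\ell$.

By hypercontractivity~\cite[Chapter 10]{OD14}, the $L^p$ norm of a polynomial of degree $a$ in independent Bernoulli variables is at most $(C_0p)^{a/2}$ times its $L^2$ norm, with $C_0$ depending only on $\rho$. If $\ell\geq4C_0pr$, summing over $a\geq d$ gives the claim. Otherwise $\ell\lesssim1$, and the claim follows from $\|g^\ell\|_\infty\leq\|g\|_\infty$.
\end{proofOF}

\section{The dressed density}\label{sectDressed}
In this section we add a gradient to the occupation variables, in such a way that each of the three moves (\ref{eqMoves}) transports the new density almost rigidly.

\subsection{Definition and local identities}
Let $\delta_0=\frac12\min(\rho,1-\rho)$ and fix
\begin{equation}\label{eqDelta}
N^{-1/4}\leq\delta\leq\delta_0,\qquad\rho_\pm=\rho\pm\delta,\qquad M=\lceil\delta^{-2}\ln^2N\rceil .
\end{equation}
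All estimates will be uniform in $\delta$. We first work on $\Z$, with $\eta$ Bernoulli of density $\rho$. Let $\xi_y$ be Bernoulli variables, independent of each other and of $\eta$, with mean $\rho_-$ for $y\leq0$ and $\rho_+$ for $y\geq1$. Define a two-sided walk by
\[
R(0)=0,\qquad R(y)-R(y-1)=\eta_y-\xi_y .
\]
It has drift $-\delta$ in both directions away from the origin. Let $\psi=\max_yR(y)$, and let $A$ be the finite set where the maximum is attained. Set
\begin{equation}
\psi^M=\max_{|y|\leq M}R(y),\qquad f=\E[\psi^M\,|\,\eta],\qquad\zeta_y=\eta_y+f_y-f_{y-1}.
\end{equation}
We call $\zeta$ the \emph{dressed density}. Since $M\ll N$, the functions $f$, $\zeta_y$ and $L_if$ make sense on the ring as well. By Hoeffding's inequality, $\|\psi-\psi^M\|$ is negligible.

We will use that the maximum of either half of the walk is geometric. Indeed, the steps are at most $1$, so the maximum equals $a\geq0$ with probability $(1-\theta)\theta^a$. Here $\theta$ is the ratio of the probabilities of an up step and a down step, and $c\delta\leq-\ln\theta\leq C\delta$.

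Let $J^i$ be the current of $L_i$ across the bond $(0,1)$, so that $L_i\eta_y=J^i_{y-1}-J^i_y$.

\begin{lem}\label{LemLocal}
For $i=1,2,3$, the function
\begin{equation}\label{eqei}
e^i=L_if-J^i+j_i(\rho)+j_i'(\rho)(\zeta_1-\rho)
\end{equation}
satisfies $\|e^i\|\lesssim\delta^2$.
\end{lem}
\begin{proofOF}{Lemma~\ref{LemLocal}}
\emph{Step 1: the effect of a move.} Let $\mathsf h$ be a height function with increments $\mathsf h(y)-\mathsf h(y-1)=\eta_y$, such that $\mathsf h(y)$ decreases by one when a particle crosses from $y$ to $y+1$ and increases by one in the opposite case. Then $L_i\psi-J^i$ is the rate of change of $\max_y(\mathsf h(0)+R(y))$, and $\mathsf h(0)+R(y)$ differs from $\mathsf h(y)$ by a function of $\xi$ alone.

The move $10\to01$ at $(y,y+1)$ lowers $\mathsf h(y)$. It lowers the maximum exactly when $A=\{y\}$, and in that case the move is allowed. The move $01^l\to1^l0$ on $[z,z+l]$ raises $\mathsf h$ on $[z,z+l-1]$, where $R$ is non-decreasing. It raises the maximum exactly when $y=z+l-1$ lies in $A$. Without the cutoff $l_0$, these moves are in bijection with the $y$ such that $\eta_{y+1}=1$. Similarly, the move $0^l1\to10^l$ on $[y,y+l]$ raises the maximum exactly when $y\in A$. The three rates of change are therefore
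\[
d_1=-\Id\{|A|=1\},\quad d_2=\#\{y\in A:\eta_{y+1}=1\},\quad d_3=\#\{y\in A:\eta_y=0\}.
\]
The cutoffs $M$ and $l_0$ play no role if $R(y)\leq-2$ for all $|y|\geq M$ and $\eta$ has no run of $l_0$ equal values in $[-2M,2M]$. This event has a complement of negligible probability, and all variables involved have $L^4$ norms bounded by a power of $N$. Hence
\begin{equation}\label{eqStep1}
\big\|L_if-J^i-\E[d_i\,|\,\eta]\big\|\quad\text{is negligible.}
\end{equation}

\emph{Step 2: averaging over $\xi$.} Write $\mathbf P$ and $\mathbf E$ for probability and expectation given $\eta$. Let
\[
u_-=\max_{y\leq-1}R(y)-R(-1),\qquad u_+=\max_{y\geq1}R(y)-R(1).
\]
These variables do not involve $\xi_0$ or $\xi_1$, and
\begin{equation}\label{eqPsi}
\psi=\max(u_-+\xi_0-\eta_0,\ 0,\ u_++\eta_1-\xi_1).
\end{equation}
Put $p=\mathbf P(u_+>u_-)$ and $\e=\mathbf P(|u_+-u_-|\leq2)$. If $u_+\geq u_-+3$, then $A\subset[1,\infty)$. If $u_-\geq u_++3$, then $A\subset(-\infty,-1]$. We claim that
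\begin{equation}\label{eqStep2}
\mathbf E\,d_i=-p\,j_i(\rho_+)-(1-p)\,j_i(\rho_-)+\Or(\delta\e).
\end{equation}

Consider $i=2$. The event $\{y\in A,\eta_{y+1}=1\}$ forces $\xi_{y+1}=1$. Changing $\xi_{y+1}$ to $0$ maps it bijectively onto the event $\{\min A=y+1\}$. Summing over $y$ we get
\[
\mathbf E\,d_2=\frac{\rho_+}{1-\rho_+}\mathbf P(\min A\geq1)+\frac{\rho_-}{1-\rho_-}\mathbf P(\min A\leq0).
\]
The two coefficients differ by $\Or(\delta)$ and $\mathbf P(\min A\geq1)=p+\Or(\e)$, which gives (\ref{eqStep2}). For $i=3$, the event $\{y\in A,\eta_y=0\}$ forces $\xi_y=0$. Changing $\xi_y$ to $1$ maps it bijectively onto $\{\max A=y-1\}$, and we conclude in the same way.

Consider $i=1$. The event $A=\{y\}$ forces $(\xi_y,\xi_{y+1})=(0,1)$. Replacing $(0,1)$ by $(1,0)$ lowers $R(y)$ by one relative to all other values of $R$. For $y\neq0$ the replacement preserves probabilities and changes $\psi$ by $-\Id\{A=\{y\}\}$. Therefore
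\[
\mathbf P(A=\{y\})=\mathbf E[(\xi_{y+1}-\xi_y)\psi]=c_{y+1}-c_y,\qquad y\neq0,
\]
where $c_y$ is the covariance of $\xi_y$ and $\psi$ given $\eta$. By Bessel's inequality, $c_y\to0$ as $|y|\to\infty$. For $y=0$ the replacement changes $\psi$ by $1-\Id\{A=\{0\}\}$, because $R(0)$ stays equal to $0$. With $\psi_{ab}=\mathbf E[\psi\,|\,\xi_0=a,\xi_1=b]$ we obtain
\begin{align*}
\mathbf P(|A|=1)&=c_0-c_1+(1-\rho_-)\rho_+(1+\psi_{01}-\psi_{10})\\
&=(1-\rho_-)\rho_++2\delta\,(\mathbf E\psi-\psi_{10}).
\end{align*}
The second line follows by inserting
\begin{align*}
c_0&=\rho_-(1-\rho_-)\big[\rho_+(\psi_{11}-\psi_{01})+(1-\rho_+)(\psi_{10}-\psi_{00})\big],\\
c_1&=\rho_+(1-\rho_+)\big[\rho_-(\psi_{11}-\psi_{10})+(1-\rho_-)(\psi_{01}-\psi_{00})\big]
\end{align*}
and comparing the coefficients of the $\psi_{ab}$. By (\ref{eqPsi}), $\psi_{10}-\mathbf E\psi=p\rho_++(1-p)(1-\rho_-)+\Or(\e)$. Hence
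\[
\mathbf P(|A|=1)=p\,\rho_+(1-\rho_+)+(1-p)\,\rho_-(1-\rho_-)+\Or(\delta\e),
\]
which completes the proof of (\ref{eqStep2}).

\emph{Step 3: the dressed density.} Let $u=\max_{y\leq0}R(y)$, so that $|u-u_-|\leq1$. Let $\tilde\xi$ be an independent Bernoulli variable of mean $\rho_-$. Up to negligible errors in $L^2$,
\[
f=\mathbf E\max(u,\,u_++\eta_1-\xi_1),\qquad\eta_1+f_1=\mathbf E\max(u+\tilde\xi,\,u_++\eta_1).
\]
The second maximum exceeds the first by $\xi_1$ if $u_++\eta_1>u$, and by $\tilde\xi$ otherwise. Thus $\zeta_1=p\rho_++(1-p)\rho_-+\Or(\delta\e)$, up to a negligible error. Combining this with (\ref{eqStep1}), (\ref{eqStep2}) and Taylor's formula for $j_i$, we find
\[
\|e^i\|\leq C\delta^2+C\delta\|\e\| .
\]

\emph{Step 4: ties.} It remains to show that $\|\e\|\lesssim\delta$. Let $u'_\pm$ be built from the same $\eta$ and an independent copy $\xi'$ of $\xi$. Then $\|\e\|^2$ is the probability that $|u_+-u_-|\leq2$ and $|u'_+-u'_-|\leq2$. The pairs $(u_+,u'_+)$ and $(u_-,u'_-)$ are independent. Call their laws $\pi_+$ and $\pi_-$. By the Cauchy-Schwarz inequality, $\|\e\|^2\leq25\|\pi_+\|_{\ell^2}\|\pi_-\|_{\ell^2}$. We claim that, up to a negligible error,
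\begin{equation}\label{eqTie}
\pi_+(a,a')\lesssim\frac{\delta}{1+a'} .
\end{equation}
For $a'\leq\ln^2N$ this follows from $\Pb(u_+=a)\leq C\delta$. For larger $a'$ let $l=\lfloor(a'/\ln N)^2\rfloor$. By Hoeffding's maximal inequality, the probability that the walk defining $u'_+$ reaches $a'$ within $l$ steps is negligible. If it does not, then $u'_+=a'$ means that its maximum from step $l$ on equals $a'$. Given all variables except $\xi'_2,\ldots,\xi'_{l+1}$, this prescribes their sum, so it has conditional probability at most $C/\sqrt l$. The event $u_+=a$ is determined by the conditioning, and (\ref{eqTie}) follows.

Consequently $\|\pi_+\|_{\ell^2}^2\lesssim\delta\,\E[(1+u'_+)^{-1}]\lesssim\delta^2$. The same argument applies to $\pi_-$.
\end{proofOF}

\begin{lem}\label{LemOverlap}
Let $\beta_y=\E[f\bar\eta_y\bar\eta_{y+1}]$. Then $\beta_y=0$ for $|y|>M$. Up to negligible errors, $0\leq\beta_y\leq C\delta$ for all $y$, and $\beta_y\geq c\delta$ for $1\leq y\leq\delta^{-2}$.
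\end{lem}
\begin{proofOF}{Lemma~\ref{LemOverlap}}
The first claim is clear. For the others we may replace $f$ by $\psi$. Then $\beta_y$ is $\rho^2(1-\rho)^2$ times the mean of the mixed second difference of $\psi$ in $\eta_y$ and $\eta_{y+1}$. Let $a=\max_{z\leq y-1}R(z)-R(y-1)$ and $b=\max_{z\geq y+1}R(z)-R(y+1)$, so that
\[
\psi=R(y-1)+\max(a,\ \eta_y-\xi_y,\ \eta_y+\eta_{y+1}-\xi_y-\xi_{y+1}+b).
\]
The first term is linear in $\eta$. The mixed difference of the second is
\[
\Id\{b\geq\xi_{y+1},\ b=a-1+\xi_y+\xi_{y+1}\}.
\]
The variables $a,b,\xi_y,\xi_{y+1}$ are independent, and at least one of $a,b$ is geometric. This gives $0\leq\beta_y\leq C\delta$. For $1\leq y\leq\delta^{-2}$ the variable $b$ is geometric and $\E a\leq\E\psi-\E R(y-1)\leq C/\delta$. Restricting to $\xi_y=1$, $\xi_{y+1}=0$, we get $\beta_y\geq c\,\Pb(a=b)\geq c\delta$.
\end{proofOF}

\subsection{Fourier modes}
We return to the ring. A \emph{momentum} is a number $k\in\frac{2\pi}N\Z\cap(-\pi,\pi]$ different from $0$. Given $k$, let $q=k/m$ and write $\widehat w=\sum_ye^{\I qy}w_y$, the sum being over all sites. Constants do not contribute to such a sum. So, if $w$ depends on $l$ consecutive sites, independence gives
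\begin{equation}\label{eqHat}
\|\widehat w\|^2\leq CNl\,\|w\|^2 .
\end{equation}
Define
\begin{equation}
Y=\frac1k\sum_{x\in\Z/N\Z}e^{\I kx}n_x,\quad Z=\frac1k\sum_ye^{\I qy}\zeta_y,\quad F=Z-Y,\quad V=\sum_ye^{\I qy}\bar\eta_y\bar\eta_{y+1}.
\end{equation}
Up to a bounded factor, $Y$ is a Fourier mode of the height function, and $Z$ is its dressed version. Note that $\|Z\|_\infty\leq N^3$.

\begin{prop}\label{PropDressed}
Let $\delta$ be as in (\ref{eqDelta}) and $|k|\leq\delta^2$. Then, for $i=1,2,3$,
\begin{equation}\label{eqDressed}
\|F\|^2\lesssim N\delta^{-4},\qquad\big\|(L_i-\I qj_i'(\rho))Z\big\|^2\lesssim N\delta^2,\qquad\cE(F)\lesssim N\delta^{-1}.
\end{equation}
If in addition $|k|M\leq1$, then $|\la F,V\ra|\geq cN\delta^{-1}$.
\end{prop}
\begin{proofOF}{Proposition~\ref{PropDressed}}
We have
\[
F=F^0+\frac{1-e^{\I q}}k\widehat f,\qquad F^0=\sum_y\frac{e^{\I qy}-e^{\I k\lfloor y/m\rfloor}}k\,\bar\eta_y .
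\]
The coefficient of $\widehat f$ has modulus between $c$ and $C$. The function $F^0$ is linear with bounded coefficients. Thus $\|F^0\|^2+\cE(F^0)\leq CN$ and $\la F^0,V\ra=0$. Since $\|f\|\leq C/\delta$, the bound on $\|F\|$ follows from (\ref{eqHat}).

Next, (\ref{eqei}) gives $L_i\zeta_y=-j_i'(\rho)(\zeta_{y+1}-\zeta_y)+e^i_y-e^i_{y-1}$, that is,
\[
L_iZ=j_i'(\rho)(1-e^{-\I q})Z+\frac{1-e^{\I q}}k\,\widehat{e^i}.
\]
By (\ref{eqHat}) and Lemma~\ref{LemLocal}, $\|\widehat{e^i}\|^2\lesssim NM\delta^4\lesssim N\delta^2$. Replacing $1-e^{-\I q}$ by $\I q$ costs $Cq^2\|Z\|\lesssim|k|\sqrt N$. This proves the second bound.

We have $\la\widehat f,V\ra=mN\sum_{|y|\leq M}e^{\I qy}\beta_y$. By Lemma~\ref{LemOverlap}, its modulus is $\lesssim N/\delta$, and its real part is at least $cN/\delta$ if $|k|M\leq1$. This proves the last claim.

Finally, $\cE(\widehat f)=-4\Re\la\widehat f,L_1\widehat f\ra$, because the symmetric part of $L_1$ is $\frac12\sum_y(P_{y,y+1}-1)$. Since $J^1=\eta_0(1-\eta_1)$, the definition (\ref{eqei}) reads
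\[
L_1f=e^1-(1-2\rho)(f_1-f)+(1-\rho)(\bar\eta_0-\bar\eta_1)-\bar\eta_0\bar\eta_1 .
\]
The second term multiplies $\widehat f$ by a number whose real part is $\Or(q^2)$. Therefore
\[
\cE(\widehat f)\leq C\Big(\|\widehat f\|\,\|\widehat{e^1}\|+q^2\|\widehat f\|^2+|q|\sqrt N\|\widehat f\|+|\la\widehat f,V\ra|\Big)\lesssim N\delta^{-1}.\qedhere
\]
\end{proofOF}

\section{Asymptotic analysis}\label{sectAsympt}
\subsection{The dissipative resolvent}
Fix a momentum $k$ and $\lambda>0$. For $\Re z\geq0$ define
\begin{equation}
\cA_z=zD-\I(H-vk),\qquad\Gamma_\lambda(z)=\frac\lambda N\big\la Y,\cA_z(\lambda+\cA_z)^{-1}Y\big\ra .
\end{equation}
The isolated chains correspond to the imaginary axis, since $\cA_{-\I\kappa}=-\I(H_\kappa-vk)$. As $\Re\la G,\cA_zG\ra\geq0$, the operator $\lambda(\lambda+\cA_z)^{-1}$ is a contraction. So $\Gamma_\lambda$ is holomorphic and bounded on the closed right half-plane, and $\Re\Gamma_\lambda\geq0$ there.

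\begin{lem}\label{LemCurrent}
There is a local function $w$, independent of $N$ and $k$, with $\E_{\rho'}w=\Or(|\rho'-\rho|^3)$ and
\begin{equation}\label{eqCurrent}
\Big\|(H-vk)Y-\frac{j''(\rho)}{2m}V-\sum_xe^{\I kx}w_{mx}\Big\|\leq C|k|\sqrt N .
\end{equation}
Moreover $DY=m(1-\cos k)Y$, and
\begin{equation}\label{eqMoments}
\|\cA_zY\|\leq C(1+|z|)\sqrt N,\qquad|\la Y,\cA_zY\ra|\leq C(1+|z|)N .
\end{equation}
\end{lem}
\begin{proofOF}{Lemma~\ref{LemCurrent}}
The continuity equation and $H1=0$ give $\I HY=k^{-1}(e^{\I k}-1)\sum_xe^{\I kx}J_x1$. The local function $J_01$ has mean $j(\rho')$ at density $\rho'$. Take
\[
w=J_01-j(\rho)-v(n_0-m\rho)-\frac{j''(\rho)}{2m}\sum_{y=0}^{m-1}\bar\eta_y\bar\eta_{y+1}.
\]
Then (\ref{eqCurrent}) follows from $k^{-1}(e^{\I k}-1)=\I+\Or(k)$ and $e^{\I qy}=e^{\I k\lfloor y/m\rfloor}+\Or(k)$. The formula for $DY$ follows from $Dn_x=\frac m2(2n_x-n_{x-1}-n_{x+1})$. Together they give the first bound in (\ref{eqMoments}).

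For the second bound note that $\|Y\|^2=\chi N/k^2$ and $\la Y,V\ra=0$. The remaining term is $(N/k)\sum_xe^{-\I kx}\Cov(n_x,w)$. It is $\Or(N)$, because $\sum_x\Cov(n_x,w)=0$.
\end{proofOF}

\begin{prop}[Bounds at $z=1$]\label{PropResolvent}
In (a) and (b), let $\lambda=\delta^3$ with $\delta$ as in (\ref{eqDelta}).
\begin{itemize}
\item[(a)] If $|k|\leq\delta^2$, then $\Re\Gamma_\lambda(1)\lesssim\lambda^{-1/3}$.
\item[(b)] If $j''(\rho)\neq0$, $\delta\leq N^{-1/12}$ and $|k|M\leq1$, then $|\Gamma_\lambda(1)|\gtrsim\lambda^{-1/3}$.
\item[(c)] If $j''(\rho)=0$ and $k^2\leq\lambda$, then $\Re\Gamma_\lambda(1)\lesssim1$.
\end{itemize}
\end{prop}
\begin{proofOF}{Proposition~\ref{PropResolvent}}
Write $\cA=\cA_1$, $\Gamma=\Gamma_\lambda(1)$ and
\[
\|G\|_\lambda^2=\lambda\|G\|^2+\la G,DG\ra=\Re\la G,(\lambda+\cA)G\ra .
\]
Let $U=(\lambda+\cA)^{-1}\cA Y$, so that $\lambda U=\cA(Y-U)$. Then
\[
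N\Gamma=\lambda\la Y,U\ra=\lambda\|U\|^2+\la Y-U,\cA(Y-U)\ra .
\]
Since $\la Y,DY\ra\leq CN$, taking real parts gives
\begin{equation}\label{eqGammaU}
\big|(N\Re\Gamma)^{1/2}-\|U\|_\lambda\big|\leq C\sqrt N .
\end{equation}

(a) We have $vk=qj'(\rho)$. By (\ref{eqB}) and (\ref{eqSpeeds}), up to a negligible error,
\[
\I(H-vk)Z=BZ+\sum_i\alpha_i\big(L_i-\I qj_i'(\rho)\big)Z .
\]
Apply Proposition~\ref{PropComparison} to the first term and Proposition~\ref{PropDressed} to the others. Using (\ref{eqDE}), $\cE(Z)\lesssim N/\delta$ and $\lambda=\delta^3$, we obtain for every $G$
\begin{equation}\label{eqKey}
|\la G,\cA Z\ra|+|\la G,\cA^*Z\ra|\lesssim(N/\delta)^{1/2}\|G\|_\lambda,\qquad\|F\|_\lambda\lesssim(N/\delta)^{1/2}.
\end{equation}
Now $(\lambda+\cA)(U+F)=\lambda F+\cA Z$. Taking the scalar product with $U+F$ gives $\|U+F\|_\lambda\lesssim(N/\delta)^{1/2}$. The same bound follows for $\|U\|_\lambda$, and (\ref{eqGammaU}) gives (a).

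(b) By Lemma~\ref{LemCurrent} and Propositions~\ref{PropCubic} and~\ref{PropDressed},
\[
\Big|\la F,\cA Y\ra+\I\frac{j''(\rho)}{2m}\la F,V\ra\Big|\lesssim\sqrt N\,\cE(F)^{1/2}+|k|\sqrt N\|F\|\lesssim N\delta^{-1/2}.
\]
Since $\delta\leq N^{-1/12}$ and $|\la F,V\ra|\geq cN/\delta$, it follows that $|\la F,\cA Y\ra|\geq cN/\delta$. On the other hand, $\cA Y=\lambda U+\cA U$ and $F=Z-Y$ give
\[
\la F,\cA Y\ra=\lambda\la F,U\ra+\la\cA^*Z,U\ra-\la Y,\cA Y\ra+N\Gamma .
\]
By (\ref{eqKey}), (\ref{eqGammaU}) and (\ref{eqMoments}) we conclude that
\[
\delta^{-1}\lesssim\delta^{-1/2}\big(|\Gamma|^{1/2}+1\big)+|\Gamma| .
\]
As $\delta\leq N^{-1/12}$, this implies $|\Gamma|\gtrsim\delta^{-1}$.

(c) In this case Lemma~\ref{LemCurrent} and Proposition~\ref{PropCubic} give $|\la G,\cA Y\ra|\lesssim\sqrt N\|G\|_\lambda$. Hence $\|U\|_\lambda\lesssim\sqrt N$, and (\ref{eqGammaU}) applies.
\end{proofOF}

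\subsection{Spectral averaging}
We now give $\kappa$ the Cauchy distribution $\dx\kappa/(\pi(1+\kappa^2))$, and write $\Pb_\kappa$ and $\E_\kappa$ for the corresponding probability and expectation. This distribution is the harmonic measure of the right half-plane seen from $z=1$. Therefore
\begin{equation}\label{eqPoisson}
\E_\kappa\Re\Gamma_\lambda(-\I\kappa)=\Re\Gamma_\lambda(1),\qquad\E_\kappa|\Gamma_\lambda(-\I\kappa)|^{-1/2}\leq\sqrt2\,|\Gamma_\lambda(1)|^{-1/2}.
\end{equation}
For the second relation, apply Poisson's formula to the bounded holomorphic function $(\Gamma_\lambda+a)^{-1/2}$ with $a>0$, whose argument lies in $[-\pi/4,\pi/4]$, and let $a\to0$.

Let $\mu$ be $1/N$ times the spectral measure of $H_\kappa-vk$ in the vector $(H_\kappa-vk)Y$. By (\ref{eqMoments}) its total mass is at most $C(1+\kappa^2)$. The spectral theorem gives
\begin{equation}\label{eqGammaMu}
\Gamma_\lambda(-\I\kappa)=-\frac\I N\la Y,(H_\kappa-vk)Y\ra+\int\frac{\mu(\dx\omega)}{\lambda-\I\omega},
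\end{equation}
where the first term is purely imaginary and $\Or(1+|\kappa|)$. The quantity we are after is
\begin{equation}\label{eqW}
W_k(t)=\frac1N\big\|e^{\I t(H_\kappa-vk)}Y-Y\big\|^2=\int\frac{2-2\cos\omega t}{\omega^2}\,\mu(\dx\omega).
\end{equation}
Since $Y$ lies in the original Hilbert space, $W_k$ does not depend on how $h$ was extended.

\begin{prop}[Bounds on a ring]\label{PropRing}
Let $T$ be a large integer and $N=T^4$.
\begin{itemize}
\item[(a)] If $|k|\leq T^{-2/3}$, then $\E_\kappa\sup_{t\leq2T}W_k(t)\lesssim T^{4/3}$.
\item[(b)] If $j''(\rho)\neq0$, there is a $C$ such that, for $|k|\leq T^{-2/3}(\ln T)^{-C}$,
\[
\Pb_\kappa\Big(\inf_{T\leq t\leq2T}W_k(t)<T^{4/3}(\ln T)^{-C}\Big)\leq(\ln T)^{-2}.
\]
\item[(c)] If $j''(\rho)=0$ and $|k|\leq T^{-1/2}$, then $\E_\kappa\sup_{t\leq2T}W_k(t)\lesssim T$.
\end{itemize}
\end{prop}
\begin{proofOF}{Proposition~\ref{PropRing}}
For $0\leq t\leq2T$ the integrand in (\ref{eqW}) is at most $C/(T^{-2}+\omega^2)$. Thus $W_k(t)\leq CT\Re\Gamma_{1/T}(-\I\kappa)$. Parts (a) and (c) follow from (\ref{eqPoisson}) and Proposition~\ref{PropResolvent}.

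We turn to (b). We have $\mu([-\lambda,\lambda])\leq2\lambda\Re\Gamma_\lambda(-\I\kappa)$. So $\E_\kappa\mu([-\lambda,\lambda])\lesssim\lambda^{2/3}$ for $1/T\leq\lambda\leq\delta_0^3$, and a dyadic decomposition gives
\[
\E_\kappa\int_{1/T<|\omega|\leq\delta_0^3}\frac{\mu(\dx\omega)}{|\omega|}\lesssim T^{1/3}.
\]
The region $|\omega|>\delta_0^3$ contributes at most $C(1+\kappa^2)$ to the integral.

Let $\lambda=T^{-1}(\ln T)^{-a}$, with $a>0$ to be chosen. Proposition~\ref{PropResolvent}(b) applies to this $\lambda$ if the constant $C$ in the statement is large enough in terms of $a$. By Markov's inequality and (\ref{eqPoisson}) there is a constant $C_1$, independent of $a$, such that with probability at least $1-(\ln T)^{-2}$,
\[
|\kappa|\leq(\ln T)^3,\quad\int_{|\omega|>1/T}\frac{\mu(\dx\omega)}{|\omega|}\leq T^{1/3}(\ln T)^{C_1},\quad|\Gamma_\lambda(-\I\kappa)|\geq\frac{\lambda^{-1/3}}{(\ln T)^{C_1}}.
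\]
Choose $a=6C_1+3$. The last lower bound is then $T^{1/3}(\ln T)^{C_1+1}$. On this event (\ref{eqGammaMu}) gives
\[
T^{1/3}(\ln T)^{C_1+1}\leq C(\ln T)^3+\lambda^{-1}\mu([-1/T,1/T])+T^{1/3}(\ln T)^{C_1}.
\]
Hence $\mu([-1/T,1/T])\geq\lambda T^{1/3}$ for large $T$. For $|\omega|\leq1/T$ and $T\leq t\leq2T$ the integrand in (\ref{eqW}) is at least $cT^2$. Therefore $W_k(t)\geq cT^{4/3}(\ln T)^{-a}$.
\end{proofOF}

\subsection{The infinite chain}
\begin{proofOF}{Theorem~\ref{ThmMain}}
It suffices to treat $\kappa$ in a bounded interval. The implied constants in the comparison between ring and line, and the constants $c',C'$ below, may depend on this interval. Let $T$ run over the powers of $2$, let $N=T^4$, and let $T\leq t\leq2T$.

By the Lieb-Robinson bound~\cite{LR72,NOS06}, for $d\geq C'T$ the operator $n_x(t)$ differs by at most $C'e^{-c'd}$ in norm from its evolution under the interactions within distance $d$ of $x$. Since the state is a product, $S(x,t)$ decays exponentially for $|x|\geq C'T$, both on $\Z$ and on the ring, and the two versions of $S$ differ by a negligible amount. In particular $\sum_xS(x,t)=\chi$.

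\emph{The width.} On the infinite chain define, for real $k$ and $y$,
\[
\Delta(k,y)=2\Re\sum_{x\in\Z}\big(1-e^{-\I k(x-y)}\big)S(x,t).
\]
On a ring, with $k$ a momentum, the same expression equals $k^2N^{-1}\|e^{-\I ky}e^{\I tH_\kappa}Y-Y\|^2$. Letting the ring grow, we see that $\Delta\geq0$ and that $\sqrt{\Delta(k,y)}$ is Lipschitz in $y$ with constant $\sqrt\chi|k|$.

The function $k\mapsto\Delta(k,vt)$ is non-negative and vanishes at $0$, so its derivative vanishes there too. Its third derivative is $\Or(T^4)$. Hence $\overline W_k(t)=\Delta(k,vt)/k^2$ is Lipschitz in $k$ with constant $\Or(T^4)$, and $\overline W_0(t)=\sigma^2(t)$. For every momentum $k$ of our ring we thus have $\overline W_{k'}(t)=W_k(t)+\Or(1)$ whenever $|k'-k|\leq2\pi/N$. In particular,
\begin{equation}\label{eqSigmaW}
\sigma^2(t)=W_{2\pi/N}(t)+\Or(1).
\end{equation}

\emph{The height.} Let $Q^{(y)}$ be the translate of $Q(x,t)$ by $y$ spins. The continuity equation gives $Q^{(y-1)}-Q^{(y)}=n_{y+x}(t)-n_y$. Both sides are stationary sequences in $y$ with summable covariances, and the right side has spectral density $\Delta(k,x)$. Therefore
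\[
\Var Q(x,t)=\frac1{2\pi}\int_{-\pi}^\pi\frac{\Delta(k,x)}{|1-e^{\I k}|^2}\,\dx k .
\]
Replacing $x=\lfloor vt\rfloor$ by $vt$ changes the square root of this integral by $\Or(1)$. It follows that
\begin{equation}\label{eqVarW}
\frac{c'}N\sum_kW_k(t)-C'\leq\Var Q(\lfloor vt\rfloor,t)\leq\frac{C'}N\sum_kW_k(t)+C',
\end{equation}
where the sums are over all momenta.

\emph{Upper bounds.} We always have $W_k(t)\leq4\chi/k^2$. Use this for $|k|>T^{-2/3}$ and Proposition~\ref{PropRing}(a) for the other momenta. The result is
\[
\E_\kappa\sup_{t\leq2T}W_{2\pi/N}(t)\lesssim T^{4/3},\qquad\E_\kappa\sup_{t\leq2T}\frac1N\sum_kW_k(t)\lesssim T^{2/3}.
\]
By Markov's inequality, the same bounds hold without the expectation, with a larger power of $\ln T$, outside a set of probability $(\ln T)^{-2}$. These probabilities are summable over the powers of $2$, and the Cauchy distribution is equivalent to Lebesgue measure. The Borel-Cantelli lemma, (\ref{eqSigmaW}) and (\ref{eqVarW}) give the upper bounds in (a). Part (b) follows in the same way from Proposition~\ref{PropRing}(c), splitting the momenta at $|k|=T^{-1/2}$.

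\emph{Lower bounds.} Let $j''(\rho)\neq0$. Proposition~\ref{PropRing}(b) with $k=2\pi/N$, the Borel-Cantelli lemma and (\ref{eqSigmaW}) give the lower bound in (\ref{eqMain1}).

Now consider all momenta with $|k|\leq T^{-2/3}(\ln T)^{-C}$. By Proposition~\ref{PropRing}(b) and Markov's inequality, with probability at least $1-2(\ln T)^{-2}$, at least half of them satisfy $W_k(t)\geq T^{4/3}(\ln T)^{-C}$ for all $t\in[T,2T]$. In that case $N^{-1}\sum_kW_k(t)\geq cT^{2/3}(\ln T)^{-2C}$. The Borel-Cantelli lemma and (\ref{eqVarW}) give the lower bound in (\ref{eqMain2}).
\end{proofOF}

\begin{proofOF}{Theorem~\ref{ThmLimit}}
Here $m=1$. On a ring,
\[
\I H=\frac12\sum_y(\eta_y-\eta_{y+1})(P_{y,y+1}-1),\qquad-D=\frac12\sum_y(P_{y,y+1}-1).
\]
So, for real $z\geq1$, the operator $\I H-zD$ generates ASEP with right jump rate $(z+1)/2$ and left jump rate $(z-1)/2$.

Take $N=\lceil T^2\rceil$. Let $G_i^T$ be multiplication by $G_i(X_T(\cdot,\tau_i))$, with $n_y(\tau_iT)$ replaced by $\eta_y$ in (\ref{eqXT}). Define
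\[
\Psi_T(z)=\big\la1,\,G_1^T\,e^{(\tau_2-\tau_1)T(\I H-zD)}\,G_2^T\cdots e^{(\tau_l-\tau_{l-1})T(\I H-zD)}\,G_l^T\,1\big\ra .
\]
This function is entire. On $\Re z\geq0$ it is bounded by $\prod_i\|G_i\|_\infty$, because the exponentials are contractions. Let $\Psi$ denote the right side of (\ref{eqLimit}). For real $z\geq1$ we have $\Psi_T(z)\to\Psi$, by the finite speed of propagation in ASEP and the quoted result of~\cite{ACH24}. By Vitali's theorem, $\Psi_T(z)\to\Psi$ whenever $\Re z>0$.

The functions $\kappa\mapsto\Psi_T(-\I\kappa)$ are bounded in $L^\infty(\R)$, and their Poisson integrals are the values $\Psi_T(z)$. Any weak-$*$ limit point thus has the constant Poisson integral $\Psi$, so it equals $\Psi$ almost everywhere. Hence $\int\Psi_T(-\I\kappa)w(\kappa)\,\dx\kappa\to\Psi$.

Finally, $\Psi_T(-\I\kappa)$ is the correlation function in (\ref{eqLimit}) for the chain $H_\kappa$ on the ring. For each $\kappa$, its difference from the one on $\Z$ tends to zero by the Lieb-Robinson bound. Dominated convergence ends the proof.
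\end{proofOF}

\end{document}
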